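\documentclass[a4paper,10pt]{amsart}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\newcommand{\loc}{\mathrm{loc}}

\title{Defective coloring by local algorithms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A coloring is \emph{$d$-defective} if no vertex has more than $d$ neighbors of its own color. Graphs of maximum degree $\Delta$ have $(\Delta/p)$-defective colorings with $p$ colors, but the fast distributed algorithms found in 2009 by Barenboim and Elkin and by Kuhn use on the order of $p^2$ colors. We prove that the square is necessary. If $d<\Delta/\sqrt c-3\sqrt{\Delta\ln c}$, then computing a $d$-defective $c$-coloring takes $\Omega(\log_\Delta n)$ rounds deterministically and $\Omega(\log_\Delta\log n)$ rounds with randomness, even on trees. Consequently, for $\sqrt{\Delta\ln\Delta}\ll d\ll\Delta$ the least number of colors achievable in $O(\log^*n)$ rounds is $(1+o(1))(\Delta/d)^2$. We also show that the least defect achievable in this time with three colors is $2\Delta/3+O(1)$.
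\end{abstract}

\maketitle

\section{Introduction}

A \emph{$c$-coloring} of a graph $G$ is any map $V(G)\to[c]$. It is \emph{$d$-defective} if every vertex shares its color with at most $d$ of its neighbors. Lov\'asz~\cite{lovasz} observed that a $c$-coloring with the fewest monochromatic edges has defect at most $\Delta/c$, where $\Delta$ is the maximum degree. His argument optimizes over the whole graph. In this note we determine what is lost when each vertex must choose its color after seeing only a small part of the graph.

We work in Linial's LOCAL model~\cite{linial}. The vertices of an $n$-vertex graph know $n$ and $\Delta$ and have distinct identifiers. In each round they exchange arbitrary messages with their neighbors, and at the end each vertex outputs its color. In a randomized algorithm the vertices also have private random bits, and the output must be correct with probability at least $1-1/n$. Let $\chi^d_{\loc}(\Delta)$ be the least $c$ such that some deterministic algorithm finds a $d$-defective $c$-coloring of every graph of maximum degree at most $\Delta$ in $O(\log^*n)$ rounds. Here the implicit constant may depend on $\Delta$ in any way.

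Defective colorings became a basic tool of distributed computing when Barenboim and Elkin~\cite{be} and Kuhn~\cite{kuhn} used them to find a proper $(\Delta+1)$-coloring in $O(\Delta+\log^*n)$ rounds. They achieve defect $O(\Delta/p)$ with $O(p^2)$ colors. The square is easy to see in the following well-known algorithm. Sweep through the classes of a proper coloring, and let each vertex choose an element of $[p]$ that is least used by its earlier neighbors. Then do the same in the reverse order. The resulting pairs form a $p^2$-coloring of defect at most $\Delta/p$, so
\begin{equation}\label{eq:upper}
\chi^d_{\loc}(\Delta)\le\min\Big\{\Delta+1,\ \Big\lceil\frac{\Delta+1}{d+1}\Big\rceil^2\Big\}.
\end{equation}
With more time, the Lov\'asz Local Lemma reduces the number of colors to $O(\Delta/d)$ when $d=\Omega(\log\Delta)$, see~\cite{cps}. Whether a fast algorithm can avoid the square is a question going back to Barenboim and Elkin~\cite[Chapter~11]{book}; see also~\cite{auto,fuchs}. We consider it in the following form.

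\begin{problem}\label{prob}
Is $\chi^d_{\loc}(\Delta)=O(\Delta/d)$? If not, can the quadratic dependence on $\Delta/d$ in~\eqref{eq:upper} be improved at all?
\end{problem}

The strongest earlier lower bounds known to us are the following. Balliu, Brandt, Kuhn and Olivetti~\cite{hide} proved that $\chi^d_{\loc}(\Delta)>\Delta/(d+1)$, even on trees. Balliu, Hirvonen, Lenzen, Olivetti and Suomela~\cite{weak} showed that fast algorithms cannot achieve defect $\Delta-2$ with two colors, but can achieve defect $2\Delta/3$ with three. Balliu, Brandt, Kuhn, Olivetti and Saarhelo~\cite{auto} showed that they cannot achieve defect $(\Delta-3)/2$ with three colors.

We answer both parts of Problem~\ref{prob} in the negative. Call a triple $(\Delta,c,d)$ \emph{hard} if computing a $d$-defective $c$-coloring of $n$-vertex trees of maximum degree at most $\Delta$, with identifiers in $[n]$, requires more than $\frac1{42}\log_\Delta n-2$ rounds deterministically and more than $\frac12\log_\Delta\log_2n-5$ rounds with randomness.

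\begin{theorem}\label{thm1}
Let $\Delta,c\ge2$ and $d\ge0$ be integers. If
$$d<\frac{\Delta}{\sqrt c}-3\sqrt{\Delta\ln c},$$
then $(\Delta,c,d)$ is hard.
\end{theorem}

When $c$ is a perfect square, the algorithm above achieves defect $\Delta/\sqrt c$. Thus even the leading constant in Theorem~\ref{thm1} is best possible. In terms of the number of colors, we obtain the following.

\begin{corollary}\label{cor}
If $\Delta/d\to\infty$ and $d/\sqrt{\Delta\ln\Delta}\to\infty$, then
$$\chi^d_{\loc}(\Delta)=(1+o(1))(\Delta/d)^2.$$
Moreover,~\eqref{eq:upper} is tight up to a constant factor for $\sqrt{\Delta\ln\Delta}\le d<\Delta$, and up to a factor $O(\log\Delta)$ for all smaller $d$.
\end{corollary}

For three colors, Theorem~\ref{thm1} raises the bound of~\cite{auto} from about $\Delta/2$ to about $\Delta/\sqrt3$. A variant of the proof matches the algorithm of~\cite{weak} up to an additive constant.

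\begin{theorem}\label{thm2}
If $\Delta\ge6$ and $0\le d<\lfloor2\Delta/3\rfloor-2$, then $(\Delta,3,d)$ is hard.
\end{theorem}

We have not been able to remove the logarithmic factor that Corollary~\ref{cor} leaves for small defects.

\begin{problem}
Is $\chi^d_{\loc}(\Delta)=\Omega(\Delta)$ for all $d\le\sqrt\Delta$?
\end{problem}

One step of our approach resembles the work of Norin and Steiner~\cite{ns} on defective colorings of blowups $G\boxtimes K_m$. They regard the colors on a fiber as a list for the corresponding vertex of $G$, and recover a coloring of $G$ by choosing a transversal of the fibers. Hence a graph that is difficult to color has no blowup with a very good defective coloring. A similar principle holds here for a graph whose vertices are the identifiers. An algorithm with relative defect $\varepsilon=d/\Delta$ yields a coloring of a blowup of a large part of this graph, in which at most roughly an $\varepsilon^2$ fraction of the edges between adjacent fibers is monochromatic. A transversal then shows that $\varepsilon^2$ cannot be much smaller than $1/c$. A random transversal suffices here, whereas~\cite{ns} needs Haxell's theorem. The proof of Theorem~\ref{thm2} also has a step resembling their way of enforcing a list, which spends one neighbor on each missing color.

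The coloring of the blowup comes from games introduced by Marks~\cite{marks}, which Brandt et al.~\cite{brandt} adapted to the LOCAL model using graphs of identifiers. We add a secret color to these games and use mixed strategies. The square arises from Kitaev's product bound for coin flipping (see~\cite{abdr}), whose classical case we reprove in Lemma~\ref{lem:edge}. Randomized algorithms are handled by the union bound of Chang, Kopelowitz and Pettie~\cite{ckp}.

\medskip
\paragraph*{\textbf{Notation.}}
We write $[k]=\{1,\dots,k\}$. The blowup $G\boxtimes K_m$ has a clique $\{v\}\times[m]$, called a \emph{fiber}, for each $v\in V(G)$, and the fibers of adjacent vertices are completely joined. A \emph{typed graph} is a simple graph $H$ in which every edge has a \emph{type} in $[\Delta]$. Its spanning subgraph formed by the edges of type $i$ is $H_i$. Let $\mathbb T$ be the infinite typed tree in which every vertex meets exactly one edge of each type. We fix a root $o$, write $o_i$ for its neighbor along the edge of type $i$, and write $B_t$ for the ball of radius $t$ around $o$. For each vertex $x$ there is a unique type-preserving automorphism of $\mathbb T$ sending $o$ to $x$. For $x=o_i$, it exchanges $o$ and $o_i$.

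\section{Proofs of the results}

We begin with the graph of identifiers, which comes from the usual random construction of graphs of large girth.

\begin{lemma}\label{lem:id}
For all $\Delta\ge3$ and $r\ge1$ there is a nonempty typed graph $H$ with the following properties.
\begin{enumerate}
\item[(i)] $H$ has at most $\Delta^{42(r+1)}$ vertices and girth greater than $2r+2$.
\item[(ii)] Every vertex meets an edge of every type.
\item[(iii)] Whenever $V(H)=S_1\cup\dots\cup S_\Delta$, there is an $i$ such that $H_i[S_i]$ has an edge and, for every $c\le\Delta$, every $c$-coloring of $H_i[S_i]$ makes at least a $(1-1/\Delta)/c$ fraction of its edges monochromatic.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $g=2r+2$, $D=\Delta^{20}$, $N=(\Delta D)^g$ and $p=D/N$. Independently for every pair in $[N]$, make it an edge with probability $\Delta p$ and give it a uniformly random type. The expected number of cycles of length at most $g$ is at most $\sum_{j=3}^g(\Delta D)^j/(2j)\le N/3$. So with probability at least $2/3$ there are at most $N$ such cycles.

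Let $e_i(S)$ count the edges of type $i$ inside $S$. It is binomial with mean $p\binom{|S|}2\le DN/2$. By Bernstein's inequality, it differs from its mean by more than $4N\sqrt D$ with probability at most $2e^{-8N}$. Since $\Delta2^N\cdot2e^{-8N}<1/3$, there is an outcome with at most $N$ short cycles and no such deviation. Delete an edge from each short cycle. In the resulting graph,
$$\big|e_i(S)-p|S|^2/2\big|\le\eta:=6N\sqrt D\qquad\text{for all $i$ and $S$.}$$

Suppose that $|S|\ge N/(2\Delta)$, and put $K=p|S|^2/2$ and $\delta=\eta/K\le48\Delta^{-8}$. Then $0<e_i(S)\le(1+\delta)K$. By convexity, a $c$-coloring of $S$ has at least $K/c-c\eta$ monochromatic edges of type $i$. For $c\le\Delta$, the monochromatic fraction is therefore at least
$$\frac{1-c^2\delta}{c(1+\delta)}\ge\frac{1-(c^2+1)\delta}{c}\ge\frac{1-96\Delta^{-6}}c\ge\frac{1-1/\Delta}{c}.$$

Finally, as long as some vertex meets no edge of some type, delete that vertex. The vertices deleted on account of type $i$ span no edge of type $i$, so there are fewer than $N/(2\Delta)$ of them. The remaining graph $H$ has more than $N/2$ vertices and satisfies (i) and (ii). It satisfies (iii) because one of the sets $S_i$ has size at least $N/(2\Delta)$.
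\end{proof}

From now on, $H$ denotes this graph for the values of $\Delta$ and $r$ at hand. A \emph{labeling} of a subtree of $\mathbb T$ is a type-preserving homomorphism from it to $H$. By (ii), every labeling extends to any larger subtree. A \emph{rule} of radius $r$ is a function $F$ from the labelings of $B_r$ to $[c]$. Through the automorphisms of $\mathbb T$, a rule assigns a color to every vertex $x$ whose ball of radius $r$ is labeled. We denote this color by $F(x)$. The rule is \emph{$d$-defective} if in every labeling of $B_{r+1}$ at most $d$ indices $i$ satisfy $F(o_i)=F(o)$.

\begin{lemma}\label{lem:rule}
If $\Delta\ge3$ and $(\Delta,c,d)$ is not hard, then for some $r\ge1$ there is a $d$-defective rule of radius $r$ with $c$ colors.
\end{lemma}

\begin{proof}
Take an algorithm and a value of $n$ for which the number $T$ of rounds violates the definition of hardness. Put $r=T+1$ and $N=\Delta^{42(r+1)}$. A labeling maps paths to non-backtracking walks, since consecutive edges have different types. By (i), every labeling of $B_{r+1}$ is therefore injective.

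In the deterministic case $N\le n$, so we may assume $V(H)\subseteq[n]$. Define $F$ by simulating the algorithm at $o$, with labels as identifiers and types as port numbers. Any labeled copy of $B_{r+1}$ extends to a valid $n$-vertex input by attaching a path with the unused identifiers to a leaf. On this input the algorithm outputs $F(o)$ at $o$ and $F(o_i)$ at each $o_i$. Hence $F$ is $d$-defective.

In the randomized case, the number of labelings of $B_{r+1}$ is at most $N^{\Delta^{r+2}}\le2^{\Delta^{2r+7}}<n$. In particular $N\le n$ again. Give each vertex of $H$ an independent random string, and define $F$ as before, with each vertex using the string of its label. For a fixed labeling of $B_{r+1}$ these strings are independent, so the defect at $o$ exceeds $d$ with probability at most $1/n$. By the union bound, some choice of strings gives a $d$-defective rule.
\end{proof}

Fix a rule $F$ of radius $r$. For $h\in V(H)$ and $i\in[\Delta]$ we define a game $\Gamma(h,i)$ between two players, \emph{Keeper} and \emph{Copier}. Deleting the edge $oo_i$ splits $\mathbb T$ into the \emph{root side}, which contains $o$, and \emph{branch $i$}. Let $U_t$ consist of the vertices of the root side at distance $t$ from $o$, and let $W_t$ consist of the vertices of branch $i$ at distance $t$ from $o_i$. Initially $o$ has label $h$. In round $t=1,\dots,r+1$, Copier extends the labeling to $W_{t-1}$, and then Keeper extends it to $U_t$. All moves are seen by both players. We call the labeling of $B_t$ reached after round $t\ge0$ a \emph{position}. The last position determines $F(o)$ and $F(o_i)$, and neither color depends on the labels of $U_{r+1}$.

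As in~\cite{marks}, strategies can be combined in two ways.
\begin{itemize}
\item \emph{At a vertex.} Copier strategies for $\Gamma(h,1),\dots,\Gamma(h,\Delta)$ can be run simultaneously, each on its own branch, because each needs only the labeling of $B_{t-1}$ to move in round $t$. For each of them, the others together act as Keeper.
\item \emph{Along an edge.} Let $hh'\in E(H_i)$, and give $o$ and $o_i$ the labels $h$ and $h'$. Let a Keeper strategy for $\Gamma(h,i)$ label the root side. Let a Keeper strategy for $\Gamma(h',i)$ label branch $i$, through the automorphism exchanging $o$ and $o_i$. To label $U_t$ and $W_t$, respectively, they need only the labels of the sets $U_s$ and $W_s$ with $s<t$. So they can be run together, and each acts as a Copier strategy in the game of the other.
\end{itemize}

For Theorem~\ref{thm1} we use the following payoff, where $\theta\in(0,1)$ is a parameter. Before the game, Keeper chooses a \emph{target} $\alpha\in[c]$, which Copier does not see. The target is part of Keeper's strategy. At the end, Copier receives
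$$\begin{cases}1&\text{if }F(o)\ne\alpha,\\ \theta&\text{if }F(o)=F(o_i)=\alpha,\\ 0&\text{otherwise.}\end{cases}$$
This is a finite zero-sum game, so by the minimax theorem it has a value $\operatorname{val}(h,i)$ in mixed strategies. The next two lemmas analyze the two ways of combining strategies.

\begin{lemma}\label{lem:vertex}
Suppose that $F$ is $d$-defective and that some $h$ satisfies $\operatorname{val}(h,i)\ge v$ for all $i\in[\Delta]$. Then $(1-\theta)^d\le c(1-v)^\Delta$.
\end{lemma}

\begin{proof}
Take an optimal mixed Copier strategy $\sigma_i$ in each game $\Gamma(h,i)$. We may assume that $\sigma_i$ uses fresh randomness for each move, with a distribution depending only on the current position. Indeed, drawing each move from its conditional distribution given the earlier moves does not change the distribution of the play against any Keeper strategy. Run $\sigma_1,\dots,\sigma_\Delta$ simultaneously and independently. Let $\pi_t$ be the position after round $t$, and let $X$ be the final number of indices $i$ with $F(o_i)=F(o)$.

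Fix $\alpha\in[c]$. For a position $\pi$, let $f_i(\pi)$ be the largest expected value of one minus the payoff that Keeper can obtain against $\sigma_i$, starting from $\pi$ with target $\alpha$. Then $f_i\ge0$ and $f_i(\pi_0)\le1-v$. If $\pi$ is not a last position, then
$$f_i(\pi)=\mathbb E_x\max_y f_i(\pi,x,y),$$
where $x$ is the next move of $\sigma_i$ and $y$ ranges over Keeper's replies.

Given $\pi_t$, the next moves $x_1,\dots,x_\Delta$ are independent. Also $f_i(\pi_{t+1})\le\max_yf_i(\pi_t,x_i,y)$, and the right-hand side depends only on $x_i$. Therefore
$$\mathbb E\Big[\prod_if_i(\pi_{t+1})\,\Big|\,\pi_t\Big]\le\prod_i\mathbb E_{x_i}\max_yf_i(\pi_t,x_i,y)=\prod_if_i(\pi_t).$$
In the last position, the product equals $(1-\theta)^X$ if $F(o)=\alpha$ and equals $0$ otherwise. Hence
$$\mathbb E\big[\mathbf 1_{\{F(o)=\alpha\}}(1-\theta)^X\big]\le(1-v)^\Delta.$$
Summing over $\alpha$ and using $X\le d$ proves the lemma.
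\end{proof}

\begin{lemma}\label{lem:edge}
Let $hh'\in E(H_i)$. Let $\kappa$ and $\kappa'$ be mixed Keeper strategies in $\Gamma(h,i)$ and $\Gamma(h',i)$, each holding the expected payoff of every Copier strategy to at most $v$. If pure strategies are drawn independently from $\kappa$ and $\kappa'$, then their targets agree with probability at most $2v+(v/\theta)^2$.
\end{lemma}

\begin{proof}
Combine the two strategies along the edge $oo_i$, and call the event $F(o)=F(o_i)$ a \emph{match}. Each strategy faces an independent mixed Copier strategy, so it misses its target with probability at most $v$. If the targets agree and neither is missed, there is a match. It therefore suffices to show that a match has probability at most $(v/\theta)^2$.

Record the moves in the order $U_1,W_1,U_2,W_2,\dots,U_r,W_r$, and consider only partial records $w$ of positive probability. Let $p(x\mid w)$ be the conditional probability that the next move is $x$. The record begins with $w$ exactly when each of the two pure strategies is consistent with its own moves in $w$. By independence, if $\kappa$ is to move, then $p(x\mid w)$ is the probability that a strategy drawn from $\kappa$ plays $x$, given that it is consistent with $w$. So $\kappa$ moves with these same probabilities against any pure strategy of the other side under which $w$ can occur. The corresponding statement holds for $\kappa'$.

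We define three functions $m,a,b$ by backward induction. On a complete record, all three equal $1$ if there is a match and $0$ otherwise. If $\kappa$ is to move after $w$, put
$$m(w)=\sum_xp(x\mid w)\,m(wx),\qquad a(w)=\sum_xp(x\mid w)\,a(wx),\qquad b(w)=\max_xb(wx),$$
where $x$ ranges over the moves with $p(x\mid w)>0$. If $\kappa'$ is to move, use the same formulas with $a$ and $b$ exchanged. Then $m(w)\le a(w)b(w)$ for every $w$. This is clear for complete records. If $\kappa$ is to move, induction gives
$$m(w)\le\sum_xp(x\mid w)\,a(wx)b(wx)\le a(w)b(w),$$
and the other case is symmetric.

Now $m(\emptyset)$ is the probability of a match. The number $a(\emptyset)$ is the probability of a match when $\kappa'$ is replaced by a player who always chooses a move maximizing $a$. This player labels $o_i$ with $h'$, and labels $W_t$ after seeing the root side only up to $U_t$. That is a Copier strategy in $\Gamma(h,i)$. Since every match pays at least $\theta$, we get $a(\emptyset)\le v/\theta$. Likewise, $b(\emptyset)$ is achieved against $\kappa'$ by a player who labels $o$ with $h$, and labels $U_t$ after seeing the branch only up to $W_{t-1}$. That is a Copier strategy in $\Gamma(h',i)$, so $b(\emptyset)\le v/\theta$. Thus $m(\emptyset)\le(v/\theta)^2$.
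\end{proof}

We can now prove the main theorem by coloring a blowup with Keeper's targets.

\begin{proof}[Proof of Theorem~\ref{thm1}]
Since $d\ge0$, the hypothesis gives $\Delta>9c\ln c$. In particular $\Delta\ge13$ and $c\le\Delta$. Put
$$s=\sqrt{\Delta\ln c},\qquad\theta=\frac s\Delta,\qquad q=\frac{1-1/\Delta}{\sqrt c},\qquad v=\theta(q-\theta).$$
Then $s\ge3$ and $0<\theta<1/(3\sqrt c)<q$, so $v>0$. Suppose that $(\Delta,c,d)$ is not hard, and let $F$ be a $d$-defective rule given by Lemma~\ref{lem:rule}.

Let $S_i=\{h:\operatorname{val}(h,i)<v\}$. We claim that these sets do not cover $V(H)$. Suppose that they do, take $i$ as in Lemma~\ref{lem:id}(iii), and put $G=H_i[S_i]$. For each $h\in S_i$, Keeper has a mixed strategy in $\Gamma(h,i)$ that holds every Copier strategy to an expected payoff below $v$. As the game is finite and the inequality is strict, its probabilities can be taken rational. After passing to a common denominator $M$, the strategy for each $h$ is uniform on a list of $M$ pure strategies, with repetitions allowed.

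Color the vertex $(h,j)$ of $G\boxtimes K_M$ with the target of the $j$th strategy in the list of $h$. By Lemma~\ref{lem:edge}, the fraction of monochromatic edges between any two adjacent fibers is at most
$$2v+(v/\theta)^2=q^2-\theta^2<\frac{1-1/\Delta}{c}.$$
Choose one vertex from each fiber, uniformly and independently. This gives a $c$-coloring of $G$ in which the expected fraction of monochromatic edges is less than $(1-1/\Delta)/c$. That contradicts the choice of $i$ and proves the claim.

Hence some $h$ satisfies $\operatorname{val}(h,i)\ge v$ for all $i$, and Lemma~\ref{lem:vertex} gives
$$e^{-d\theta/(1-\theta)}\le(1-\theta)^d\le ce^{-v\Delta}.$$
Since $\theta\Delta=(\ln c)/\theta=s$, it follows that
$$d\ge(1-\theta)(q\Delta-2s)\ge q\Delta-(2+q)s\ge\frac\Delta{\sqrt c}-\frac34-\frac{11}4s\ge\frac\Delta{\sqrt c}-3s.$$
Here we used $q\le1/\sqrt c\le3/4$ and $s\ge3$. This contradicts the hypothesis.
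\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Let $d<\Delta$ and $c=\chi^d_{\loc}(\Delta)$. Then $2\le c\le\Delta+1$, and $(\Delta,c,d)$ is not hard. By Theorem~\ref{thm1},
$$c\ge\bigg(\frac{\Delta}{d+3\sqrt{\Delta\ln(\Delta+1)}}\bigg)^2.$$
The right-hand side is $(1-o(1))(\Delta/d)^2$ if $d/\sqrt{\Delta\ln\Delta}\to\infty$. It is $\Omega((\Delta/d)^2)$ if $d\ge\sqrt{\Delta\ln\Delta}$, and $\Omega(\Delta/\log\Delta)$ otherwise. Comparing with~\eqref{eq:upper} gives all three statements.
\end{proof}

For three colors we keep the moves of $\Gamma(h,i)$, but replace targets and payoffs by a winning condition. The games are then finite games of perfect information, so one of the players always has a pure winning strategy.

\begin{proof}[Proof of Theorem~\ref{thm2}]
Let $F$ be any rule with three colors. By Lemma~\ref{lem:rule}, it suffices to find a labeling in which at least $\lfloor2\Delta/3\rfloor-2$ neighbors of $o$ have color $F(o)$.

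For a position $\pi$ of $\Gamma(h,i)$, let the \emph{list} $L_i(\pi)$ consist of the colors $\gamma$ such that Keeper can force $F(o)=\gamma$ from $\pi$. We write $L_i(h)$ for the list of the initial position. From round $r$ on, the list is $\{F(o)\}$. For a pair $P\subset[3]$, say that Keeper \emph{wins for $P$} if some $\gamma\in P$ belongs to the list of every position of the play and $F(o_i)\ne\gamma$. Otherwise Copier wins for $P$.

For $\gamma\in P$, let $S_{i,P,\gamma}$ be the set of all $h$ such that $\gamma\in L_i(h)$ and Keeper has a winning strategy for $P$ in $\Gamma(h,i)$. We claim that this set is independent in $H_i$. Suppose that it contains both ends of an edge $hh'$, and combine winning strategies $\kappa$ and $\kappa'$ along that edge. Let $\pi_t$ and $\pi'_t$ be the positions in their respective games. Take the least $t$ such that one of $L_i(\pi_t)$ and $L_i(\pi'_t)$ does not contain $P$. By symmetry, assume that it is $L_i(\pi_t)$. Since $\kappa$ wins, $P\cap L_i(\pi_t)$ consists of a single color $\beta$.

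We now change the play on branch $i$. If $t=0$, then $\beta=\gamma\in L_i(h')$, and we replace $\kappa'$ by a strategy forcing $F(o_i)=\beta$. If $t\ge1$, then $\beta\in L_i(\pi'_{t-1})$, and we switch to such a strategy at the position $\pi'_{t-1}$. This leaves the labels of $W_0,\dots,W_{t-1}$ unchanged. In both cases $\kappa$ still reaches $\pi_t$, so $\beta$ is the only color of $P$ that can belong to all of its lists. But $F(o_i)=\beta$, so $\kappa$ loses. This contradiction proves the claim.

Let $S_i$ be the union of the six sets $S_{i,P,\gamma}$. Then $H_i[S_i]$ has a proper $6$-coloring, so by Lemma~\ref{lem:id}(iii) some $h$ lies in no $S_i$. Keeper can win for $P$ only if $P$ meets the initial list. Hence Copier has a winning strategy in $\Gamma(h,i)$ for every $i$ and every $P$. Choose pairs $P_1,\dots,P_\Delta$ such that every color lies in at least $\lfloor2\Delta/3\rfloor$ of them.

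Run Copier's winning strategies for $P_1,\dots,P_\Delta$ simultaneously, with the following modification. Suppose that at a position $\pi$ there are a branch $i$ not yet \emph{diverted} and a color $\beta\notin L_i(\pi)$ not yet \emph{forbidden}. Then we declare $\beta$ forbidden and divert branch $i$ to a strategy that ensures $F(o)\ne\beta$. Such a strategy exists because Keeper cannot force $\beta$. At every position, we repeat this step for as long as it applies.

The final color $\alpha=F(o)$ is never forbidden, so at most two branches are diverted. If branch $i$ is never diverted, then $\alpha\in L_i(\pi)$ for every position $\pi$ of the play. If also $\alpha\in P_i$, then $F(o_i)=\alpha$, since Copier wins for $P_i$. Thus at least $\lfloor2\Delta/3\rfloor-2$ neighbors of $o$ have color $\alpha$, as required.
\end{proof}

\end{document}
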